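# Conical intersections of the energy surfaces of Coulomb molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conical intersections of Born–Oppenheimer energy surfaces are central to molecular physics. Their existence is usually inferred from models and computations, and mathematical treatments assume it. We prove it for the exact Coulomb Hamiltonian. For three well-separated hydrogen atoms, the ground state is degenerate exactly at the equilateral geometries, and there the two lowest surfaces form a nondegenerate cone. For every $n\ge4$, the ground state of the neutral molecule $\mathrm H_n$ has conical intersections at geometries with no symmetry. The main step computes the gradient of the exponentially small exchange energy, with small relative error, from its exponential order alone. A separate topological argument shows that every neutral molecule with at least six nuclei has infinitely many crossings between surfaces of equal spin at geometries with no symmetry.

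## 1 Introduction

In the Born–Oppenheimer picture, nuclei move on the eigenvalue surfaces of the electronic Hamiltonian. Where two surfaces meet in a cone, transitions between them become efficient and the electronic wave function acquires a geometric phase [1, 2]. This paper concerns the existence of such points.

In Rydberg units, $N$ electrons and $M$ nuclei of charges $Z_k>0$ at distinct points $R=(R_1,\dots,R_M)$ are described by

$$
H(R)=-\Delta+V,\qquad V=-\sum_{i,k}\frac{2Z_k}{|x_i-R_k|}+V_{ee},\qquad V_{ee}=\sum_{i<j}\frac{2}{|x_i-x_j|}. \tag{1}
$$

We omit the nuclear repulsion, which adds the same smooth function to every surface.

Let $\mathcal S\subset(\mathbb R^2)^{\otimes N}$ be the space of spin states with $S_z=0$ for even $N$, and $S_z=\frac12$ for odd $N$. A permutation $\sigma$ acts on spatial functions by $U_\sigma f(x)=f(x_{\sigma(1)},\dots,x_{\sigma(N)})$, and on $\mathcal S$ by the analogous operator $P_\sigma$. The physical space is the real Hilbert space

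$$
\mathcal H=\{\psi\in L^2(\mathbb R^{3N};\mathcal S):\ (U_\sigma\otimes P_\sigma)\psi=\operatorname{sgn}(\sigma)\psi\ \text{ for all }\sigma\}.
$$

Each spin multiplet occurs once in $\mathcal H$, so the trivial spin degeneracy is removed. We write $E_1(R)\le E_2(R)\le\cdots$ for the eigenvalues on $\mathcal H$ below the essential spectrum. A geometry is *asymmetric* if the identity is the only isometry of $\mathbb R^3$ that permutes the points $R_k$.

**Definition 1.** The ground state has a *conical intersection* at $R^*$ if the following hold near $R^*$.

1. $E_2<E_3$, and the span of the two lowest eigenvectors can be identified isometrically with $\mathbb C$, continuously in $R$, so that $H(R)$ acts as
$$\xi\mapsto E_{\rm av}(R)\,\xi+z(R)\,\bar\xi ,$$
with $E_{\rm av}$ and $z$ smooth.
2. $z(R^*)=0$, and $dz(R^*)$ has real rank two.

In this case $E_{1,2}=E_{\rm av}\mp|z|$. The surfaces meet on a submanifold of codimension two, the *seam*, and separate linearly across it. The ground state $ie^{i\arg z/2}$ changes sign along a small loop around the seam, so its Berry phase is $\pi$.

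### 1.1 Physical motivation and main results

The non-crossing rule of von Neumann and Wigner [3] says that a degeneracy of a real Hamiltonian imposes two conditions. Teller [4] observed that a polyatomic molecule has enough parameters to meet both, even without symmetry. Counting parameters does not show that the particular family (1) ever meets them.

The standard example is the ground state of $\mathrm H_3$, for which Herzberg and Longuet-Higgins [5] predicted a cone and a sign change. Here symmetry explains the degeneracy and allows a linear splitting [6]. It does not show that the slope of the splitting is nonzero.

We prove the following results for (1), with no hypotheses on its spectrum.

1. For $\mathrm H_3$ with all internuclear distances sufficiently large, $E_1=E_2$ if and only if the triangle is equilateral. Each of these degeneracies is a conical intersection (Theorem 1).
2. For every $n\ge3$, the ground state of $\mathrm H_n$ has conical intersections. For $n\ge4$ they occur at asymmetric geometries (Theorem 2). The range of $n$ is optimal: the ground state of $\mathrm H_2$ is always simple, and every triangle has a mirror plane.
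3. Every neutral or positively charged molecule with at least six nuclei has infinitely many pairs of adjacent surfaces of equal spin that meet at asymmetric geometries (Theorem 3). In this generality we prove crossing, but not the conical shape.

### 1.2 Connections with earlier work and outline

The prediction in [5] rests on London's valence bond formula. Crossings without symmetry were disputed by Naqvi [7] and defended by Longuet-Higgins [8] and Mead [9]. They are now routinely found by computation [2]. Mathematical work treats the dynamics near a crossing whose existence and nondegeneracy are assumed [10, 11, 12]. We know of no earlier proof that (1) has a conical intersection.

Morgan and Simon [13] proved the expansion of the surfaces in inverse powers of the separation. The splitting studied here is smaller than every term of that expansion. Its leading behavior was derived formally by Herring and Flicker [14, 15] and by Gor'kov and Pitaevskii [16]. Even sharp asymptotics of the exchange energies would not give a cone, because the leading term of the gap vanishes on the seam and the error dominates nearby. We therefore estimate derivatives.

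Several tools are borrowed:

- Agmon's weights [17] and Hunziker's distortion [18];
- Herring's localized functions and their Wronskian current [14];
- the interaction matrix of Helffer and Sjöstrand [19].

Lemma 5 is a stationary form of the path-integral lower bounds of [20]. The identity behind Proposition 1 is analogous to Girsanov's formula for the relative entropy of two diffusions. The division of Theorem 1 into a degeneracy forced by symmetry and a slope to be shown nonzero follows [6], as does the theory of Dirac points [21]. The idea that a degeneracy at a collinear geometry forces crossings at bent ones is due to Halász, Vibók, Baer and Baer [22], who argue with a two-state degeneracy. Theorem 3 uses a higher characteristic class, which removes any assumption on multiplicities and yields nonplanar geometries.

Section 2 collects estimates for separated atoms. Section 3 computes the gradients of the exchange energies and reduces the problem to a matrix. Section 4 proves Theorems 1 and 2, and Section 5 proves Theorem 3.

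## 2 Well-separated hydrogen atoms

In Sections 2–4 we take $N=M=n$ and $Z_k=1$. Put $R_{ij}=|R_i-R_j|$ and $L=\min_{i\ne j}R_{ij}$. All estimates hold for large $L$, uniformly in $R$, with $n$ fixed. Until Section 3.3, $H$ acts on scalar functions with no symmetry condition.

### 2.1 Wells and coercivity

Define the wells

$$
W_\sigma=\{x:\ |x_{\sigma(k)}-R_k|<1\text{ for all }k\},\qquad W=W_{\rm id},\qquad B=\sum_\sigma 1_{W_\sigma},
$$

and the bilinear form

$$
Q_E(f,f')=\int\nabla f\cdot\nabla f'+(V+B-E)ff',\qquad Q_E(f)=Q_E(f,f).
$$

Let $X\subset\mathbb R^3$ be the set of points at distance greater than $\sqrt L$ from every nucleus.

**Lemma 1.** *There is $\delta>0$ such that, for real $f\in H^1$,*

$$
Q_{-n}(f)\ge3\delta\|f\|_{H^1}^2, \tag{2}
$$

$$
Q_{-n}(f)\ge\sum_i\int_{x_i\in X}\big(|\nabla_if|^2+f^2\big)+\int V_{ee}f^2-o(1)\|f\|^2. \tag{3}
$$

*The spectrum of $H$ below $-n+2\delta$ consists of $n!$ eigenvalues, all equal to $-n+o(1)$. Their spectral subspace carries the regular representation of the permutation group.*

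*Proof.* Choose smooth $\chi_0,\dots,\chi_n$ on $\mathbb R^3$ with $\sum\chi_k^2=1$ and $|\nabla\chi_k|\le CL^{-1/2}$. For $k\ge1$, require $\chi_k=1$ on $|x-R_k|\le\sqrt L/2$ and $\chi_k=0$ on $|x-R_k|\ge\sqrt L$. Put

$$h_0=-\Delta+1,\qquad h_k=-\Delta-\frac2{|x-R_k|}+1\ \ge\ \tfrac34\big(1-|\varphi_k\rangle\langle\varphi_k|\big),$$

where $\varphi_k$ is the hydrogen ground state at $R_k$.

For $\alpha\in\{0,\dots,n\}^n$, let $f_\alpha=f\prod_i\chi_{\alpha_i}(x_i)$, and let $h_\alpha$ be the sum of the operators $h_{\alpha_i}$ acting in $x_i$. The IMS localization formula gives

$$
\langle f,(H+n)f\rangle\ge\sum_\alpha\langle f_\alpha,(h_\alpha+V_{ee})f_\alpha\rangle-CL^{-1/2}\|f\|^2 .
$$

Keeping only $V_{ee}$ and the terms $h_0$ proves (3), since $\chi_0=1$ on $X$.

A nonnegative operator with a simple isolated zero eigenvalue becomes strictly positive when we add a nonnegative potential with positive expectation in its ground state. We distinguish three cases.

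- If some $\alpha_i=0$, then $h_\alpha\ge1$.
- If $\alpha_i=\alpha_j\ne0$ with $i\ne j$, then $h_\alpha+2/|x_i-x_j|\ge c$.
- If $\alpha$ is a permutation, then $h_\alpha+B\ge c$, and $h_\alpha\ge3/4$ on the orthogonal complement of one vector.

Thus $H+B+n\ge c'>0$. Together with $H\ge-\frac12\Delta-C$, this gives (2). Also $H+n\ge c'$ on a subspace of codimension $n!$.

Finally, the $n!$ functions $U_\sigma\prod_k(\chi_k\varphi_k)(x_k)$ have disjoint supports, and $H+n$ maps them to $o(1)$ in $L^2$. Their spectral projections therefore form a basis of the low spectral subspace. This proves the last two assertions. ∎

For $|E+n|\le2\delta$, the resolvent $G(E)=(H+B-E)^{-1}$ is uniformly bounded from $H^{-1}$ to $H^1$. It commutes with each $U_\sigma$, and it preserves positivity when $E$ is real.

The coordinates $y_k=x_k-R_k$ identify $W$ with a fixed product $\Omega$ of unit balls. On $L^2(\Omega)$ define

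$$
K_\sigma(R,E)=1_W\,G(E)\,U_\sigma 1_W .
$$

For real $b,b'\in L^2(W)$ we have

$$
\langle b,K_\sigma b'\rangle=Q_E(u,w),\qquad u=Gb,\quad w=GU_\sigma b'. \tag{4}
$$

### 2.2 Variation of the geometry

A dot denotes differentiation in a direction $\dot R$ with $|\dot R_k|\le1$. Fix a smooth $\eta$ equal to $1$ on $|x|\le1/8$ and to $0$ on $|x|\ge1/4$, and put

$$v(x)=\sum_k\eta\big((x-R_k)/L\big)\dot R_k .$$

Then $|Dv|\le C/L$, and $Dv=0$ within distance $L/8$ of any nucleus.

**Lemma 2.** *The operators $K_\sigma$ are real analytic in $R$ and holomorphic in $E$. With $E,b,b'$ fixed and $u,w$ as in (4), we have $\langle b,\dot K_\sigma b'\rangle=-\dot Q(u,w)$, where*

$$
\dot Q(u,w):=\int\Big(-\sum_k\nabla_ku\cdot(Dv+Dv^T)(x_k)\nabla_kw+V_1uw\Big),\qquad |V_1|\le \frac C{L^2}+\frac CLV_{ee}. \tag{5}
$$

*For $|\zeta+n|=\delta$, the operators $1_W(H-\zeta)^{-1}U_\sigma1_W$ are also real analytic in $R$. They and their gradients are uniformly bounded.*

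*Proof.* Pull back the form for the geometry $R+s\dot R$ by the diffeomorphism $x_i\mapsto x_i+sv(x_i)$. This map translates each well. Hence $B$ and the functionals defined by $b$ and $U_\sigma b'$ become independent of $s$. By Hardy's inequality, the pulled-back forms are bounded on $H^1$ and analytic in the displacement $s\dot R$. Their inverses are therefore analytic, and the derivative of (4) is minus the derivative of the form, evaluated at $(u,w)$.

Differentiating the metric gives the first term of (5). Differentiating the potential gives

$$
\dot V=\sum_{i,k}\frac{2(x_i-R_k)\cdot(v(x_i)-\dot R_k)}{|x_i-R_k|^3}-\sum_{i<j}\frac{2(x_i-x_j)\cdot(v(x_i)-v(x_j))}{|x_i-x_j|^3},
$$

which obeys the bound in (5). With $\kappa=\sum_i\operatorname{div}v(x_i)$, the Jacobian contributes

$$
\int\kappa\,\big(\nabla u\cdot\nabla w+(V+B-E)uw\big)=\tfrac12Q_E(u,\kappa w)+\tfrac12Q_E(w,\kappa u)+\tfrac12\int(\Delta\kappa)uw .
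$$

The first two terms vanish because $\kappa=0$ on the wells. Thus $V_1=\dot V+\frac12\Delta\kappa$, and $\Delta\kappa=O(L^{-3})$.

The same argument applies to $(H-\zeta)^{-1}$, which is uniformly bounded from $H^{-1}$ to $H^1$ by Lemma 1. ∎

We also need a map that collapses a neighborhood of each nucleus. Let $\lambda(t)$ equal $1$ for $t\le\sqrt L$, equal $0$ for $t\ge L/8$, and be affine in $\log t$ in between. Put

$$
p(x)=x-\sum_k\lambda(|x-R_k|)(x-R_k).
$$

Then $p=R_k$ on $|x-R_k|\le\sqrt L$, and

$$
\|Dp\|\le(1+o(1))\,1_X,\qquad Dp=I\ \text{ wherever }Dv\ne0. \tag{6}
$$

**Lemma 3.** *Let $d_\sigma=\sum_k\min(|R_{\sigma(k)}-R_k|,2L)$. For complex $E$ with $|E+n|\le L^{-1/2}$,*

$$
\|K_\sigma\|+\|\nabla_RK_\sigma\|\le e^{-d_\sigma+o(L)}.
$$

*At $E=-n+O(1/L)$, the same bound holds after any fixed number of differentiations in $E$.*

*Proof.* Fix $0<\varepsilon<1$ and let $F=(1-\varepsilon)\sum_k\min(|p(x_k)-R_k|,2L)$. By (6), $|\nabla F|^2\le(1-\varepsilon)\sum_k1_X(x_k)$ for large $L$. Combining (2) and (3) gives

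$$
\operatorname{Re}Q_E(e^{F}\bar f,e^{-F}f)=\operatorname{Re}Q_E(\bar f,f)-\int|\nabla F|^2|f|^2\ge\varepsilon\delta\|f\|_{H^1}^2 ,
$$

and likewise for $-F$. Now $F=0$ on $W$ and $F=(1-\varepsilon)d_\sigma$ on $W_\sigma$. Therefore

$$\|e^Fu\|_{H^1}\le C_\varepsilon\|b\|,\qquad \|e^{-F}w\|_{H^1}\le C_\varepsilon e^{-(1-\varepsilon)d_\sigma}\|b'\| .$$

Insert these bounds in (4) and (5), using Hardy's inequality. Since $d_\sigma\le2nL$ and $\varepsilon$ is arbitrary, the first claim follows. Cauchy's estimate gives the second. ∎

### 2.3 A positive state localized in one well

**Lemma 4.** *There are a smooth function $E_0(R)=-n+O(1/L)$ and a smooth family of nonnegative unit vectors $a(R)\in L^2(\Omega)$ such that $1$ is the largest eigenvalue of $K_{\rm id}(R,E_0)$, and is simple with eigenvector $a$. With $u=G(E_0)a$ and $\gamma=\|u\|^{-2}$,*

$$
c\le\gamma\le1,\qquad |\nabla_R E_0|+\|\nabla_R a\|+|\nabla_R\gamma|=O(L^{-2}).
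$$

*Proof.* Let $H_\infty=\sum_k(-\Delta_{y_k}-2/|y_k|)$. Decreasing $\delta$ if necessary, we have $H_\infty+1_\Omega+n\ge3\delta$. Put

$$G_\infty=(H_\infty+1_\Omega-E)^{-1},\qquad K_\infty=1_\Omega G_\infty1_\Omega .$$

The operator $H_\infty+n$ is nonnegative with one-dimensional kernel. By the Birman–Schwinger principle, the compact operator $K_\infty(-n)$ has the simple largest eigenvalue $1$.

Let $\chi=\prod_k\eta(2y_k/L)$. On its support, $Dv(x_k)=0$ and all interatomic potentials are $O(1/L)$. Applying $H+B-E$ to $\chi G_\infty b$ shows that

$$\|Gb-\chi G_\infty b\|_{H^1}\le C\|b\|/L\qquad (|E+n|\le2\delta).$$

Thus $K_{\rm id}=K_\infty+O(1/L)$. The form $\dot Q$ is $O(1/L)$ on $H^1$, and it is $O(L^{-2})$ on functions supported in $\operatorname{supp}\chi$. Hence $\nabla_RK_{\rm id}=O(L^{-2})$ on the same disc.

For real $E$ near $-n$, the largest eigenvalue $\mu(R,E)$ of $K_{\rm id}$ is therefore simple and uniformly isolated. Its normalized eigenvector $a$ can be taken nonnegative, because $K_{\rm id}$ preserves positivity. Moreover,

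$$\mu(R,-n)=1+O(1/L),\qquad \partial_E\mu=\langle a,\partial_EK_{\rm id}a\rangle=\|Ga\|^2\ge\mu^2 .$$

Define $E_0$ by $\mu=1$. The estimates follow from the implicit function theorem, perturbation theory for a simple eigenvalue, and Cauchy's estimate in $E$. ∎

From now on $Q=Q_{E_0}$, $K_\sigma=K_\sigma(R,E_0)$, and $u$ is the function of Lemma 4. Since $1_Wu=a$,

$$
-\Delta u+(V+B-1_W-E_0)u=0 . \tag{7}
$$

We use Harnack's inequality for Kato class potentials [23]. A nonnegative weak solution is continuous and satisfies $\sup u\le C\inf u$ on each ball, where $C$ depends only on the dimension, the radius and the Kato modulus of the potential. In (7) this modulus is bounded independently of $R$. Thus $u>0$ everywhere, and $u\asymp1$ on $W$.

## 3 Exchange energies and their gradients

For a transposition $\tau=(ij)$, put $w=U_\tau u$ and

$$
g=\langle a,K_\tau a\rangle=Q(u,w)=\int_Wuw=\int_{W_\tau}uw,\qquad J_{ij}=\gamma g>0 .
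$$

We call $J_{ij}$ the *exchange energy*. Harnack's inequality gives

$$
u\asymp1,\ w\asymp g\ \text{ on }W,\qquad u\asymp g,\ w\asymp1\ \text{ on }W_\tau. \tag{8}
$$

In Sections 3.1 and 3.2 we assume $r:=R_{ij}\le2L$ and write $\nu=(R_j-R_i)/r$.

### 3.1 The exponential order

**Lemma 5.** *We have $\log g=-2r+o(L)$.*

*Proof.* The upper bound is Lemma 3. For the lower bound, let $\Phi\in C_c^\infty$ be real and normalized. Testing (7) with $\Phi^2/u$ gives

$$\int|\nabla\Phi-\Phi\nabla\log u|^2\le Q(\Phi).$$

Since $\int\Phi\nabla\Phi=0$, the Cauchy–Schwarz inequality yields

$$
\Big|\int\Phi^2\,\nabla\log u\Big|\le Q(\Phi)^{1/2}. \tag{9}
$$

Fix $\varepsilon>0$. Choose normalized $\beta,\phi\in C_c^\infty(\mathbb R^3)$ with $\|\nabla\beta\|^2\le\varepsilon$ and $\langle\phi,(-\Delta-2/|y|+1)\phi\rangle\le\varepsilon$. For $0\le t\le r$, set

$$
\Phi_t=\beta(x_i-R_i-t\nu)\,\beta(x_j-R_j+t\nu)\prod_{k\ne i,j}\phi(x_k-R_k).
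$$

Discarding the remaining attractive terms gives

$$Q(\Phi_t)\le2+n\varepsilon+O(1/L)+\langle\Phi_t,(V_{ee}+B)\Phi_t\rangle .$$

The repulsion between two factors whose centers are at distance $d$ is at most $C_\varepsilon/(1+d)$. The term $B$ contributes only on a set of $t$ of measure $O_\varepsilon(1)$. Consequently

$$\int_0^rQ(\Phi_t)\,dt\le(2+n\varepsilon)r+O_\varepsilon(\log L).$$

Let $f(t)=\int\Phi_t^2\log u$. The function $\Phi_t$ is translated with speed $\sqrt2$, so (9) gives $|f'|\le(2Q(\Phi_t))^{1/2}$. Hence

$$|f(r)-f(0)|\le2r+C\varepsilon L+O_\varepsilon(\log L).$$

By (8) and Harnack's inequality, $f(0)=O_\varepsilon(1)$ and $f(r)=\log g+O_\varepsilon(1)$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

### 3.2 The gradient

The next proposition shows that Lemma 5 may be differentiated. The agreement of the upper and lower bounds forces (3) to be almost an equality for $\sqrt{uw}$, and this determines the integral (5).

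**Proposition 1.** *If $R_{ij}\le2L$, then*

$$
\log J_{ij}=-2R_{ij}+o(L),\qquad \nabla_R\log J_{ij}=-2\nabla_RR_{ij}+o(1).
$$

*Proof.* By Lemmas 4 and 5, it remains to prove $\dot g=-2\dot r g+o(g)$. Put

$$\Psi=\sqrt{uw},\qquad \theta=\tfrac12\log(w/u).$$

*Step 1: a flux identity.* We have $Q(u,f)=\int_Wuf$ and $Q(w,f)=\int_{W_\tau}wf$. Also $u\nabla w-w\nabla u=2\Psi^2\nabla\theta$, which is integrable. Let $F$ be bounded with $Fu,Fw\in H^1$. Computing $Q(w,Fu)-Q(u,Fw)$ gives

$$
2\int\Psi^2\,\nabla\theta\cdot\nabla F=\int_{W_\tau}F\Psi^2-\int_WF\Psi^2 . \tag{10}
$$

By truncation and dominated convergence, (10) holds for every Lipschitz $F$.

The truncations of $\theta$ are admissible as well, because $u$ and $w$ are comparable wherever $\theta$ is bounded. By monotone convergence, (10) holds for $F=\theta$. By (8), $\theta=\frac12\log g+O(1)$ on $W$, and $\theta=-\frac12\log g+O(1)$ on $W_\tau$. Lemma 5 now gives

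$$
\int\Psi^2|\nabla\theta|^2=gr+o(gL). \tag{11}
$$

Since $|\nabla\Psi|^2=\nabla u\cdot\nabla w+\Psi^2|\nabla\theta|^2$, we have $\Psi\in H^1$. Using (2),

$$
Q(\Psi)=g+\int\Psi^2|\nabla\theta|^2=gr+o(gL),\qquad\|\Psi\|^2=O(gL). \tag{12}
$$

*Step 2: the direction of the flux.* Take $F=\nu\cdot p(x_i)-\nu\cdot p(x_j)$. It equals $-r$ on $W$ and $r$ on $W_\tau$, so (10) gives

$$
\int\Psi^2\,\nabla\theta\cdot\nabla F=gr. \tag{13}
$$

Define

$$\mathcal I=\sum_k\int_{x_k\in X}|\nabla_k\Psi|^2+\int V_{ee}\Psi^2\ \ge0 .$$

By (3), (6) and (12),

$$\int\Psi^2|\nabla F|^2+\mathcal I\le gr+o(gL).$$

Adding (11) and subtracting twice (13), we obtain

$$
\int\Psi^2|\nabla\theta-\nabla F|^2+\mathcal I=o(gL). \tag{14}
$$

*Step 3: the derivative.* Substitute $u=\Psi e^{-\theta}$ and $w=\Psi e^\theta$ in (5):

$$
\dot Q(u,w)=2\sum_k\int\Psi^2\big(Dv(x_k)\nabla_k\theta\big)\cdot\nabla_k\theta-2\sum_k\int\big(Dv(x_k)\nabla_k\Psi\big)\cdot\nabla_k\Psi+\int V_1\Psi^2 .
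$$

The last two terms are $O(\mathcal I/L+\|\Psi\|^2/L^2)=o(g)$. In the first term, replace the last factor $\nabla_k\theta$ by $\nabla_kF$. By (11), (14) and $|Dv|\le C/L$, the error is $o(g)$.

Wherever $Dv(x_k)\neq0$, (6) shows that $\nabla_kF$ equals $\nu$ for $k=i$, equals $-\nu$ for $k=j$, and vanishes otherwise. Therefore

$$
\dot Q(u,w)=2\int\Psi^2\,\nabla\theta\cdot\nabla F_1+o(g),\qquad F_1=\nu\cdot v(x_i)-\nu\cdot v(x_j).
$$

Since $F_1=-\dot r$ on $W$ and $F_1=\dot r$ on $W_\tau$, (10) yields $\dot Q(u,w)=2\dot rg+o(g)$.

Finally, $K_\tau$ is symmetric, so

$$
\dot g=-\dot Q(u,w)+\dot E_0\|\Psi\|^2+2\langle\dot a,1_Ww\rangle .
$$

The last two terms are $O(g/L)$ by Lemma 4, (8) and (12). ∎

### 3.3 Reduction to a matrix

We write $O_1(\epsilon)$ for a smooth function of $R$ whose value and gradient are both $O(\epsilon)$.

**Proposition 2.** *On $\mathcal H$, the spectral subspace of $H$ below $-n+\delta$ can be identified isometrically with $\mathcal S$, continuously in $R$ and preserving total spin, so that $H-E_0$ becomes*

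$$
\mathcal M(R)=\sum_{i<j}J_{ij}(R)P_{(ij)}+O_1(e^{-5L/2}). \tag{15}
$$

*If an isometry of $\mathbb R^3$ maps each $R_k$ to $R_{\sigma(k)}$, then $\mathcal M(R)$ commutes with $P_\sigma$, and $J_{\sigma(i)\sigma(j)}=J_{ij}$.*

*Proof.* Let $\Pi$ be the spectral projection of $H$ below $-n+\delta$. By Lemma 1, its range in $\mathcal H$ has dimension $\dim\mathcal S$. Define $T:\mathcal S\to\mathcal H$ by

$$
T\xi=(\gamma/n!)^{1/2}\sum_\sigma\operatorname{sgn}(\sigma)\,U_\sigma u\otimes P_\sigma\xi .
$$

Put

$$\rho=(H-E_0)u=-\sum_{\pi\ne\rm id}1_{W_\pi}u,$$

and let $A$ be the inverse of $H-E_0$ on the range of $1-\Pi$, extended by zero. Since $(1-\Pi)u=A\rho$, for $k=0,1$ we have

$$
T^*\Pi(H-E_0)^kT=\gamma\sum_\sigma\operatorname{sgn}(\sigma)\Big[\langle u,(H-E_0)^kU_\sigma u\rangle-\langle\rho,A^{2-k}U_\sigma\rho\rangle\Big]P_\sigma . \tag{16}
$$

The function $\rho$ is supported in the wells. Its component in $W_\pi$, transported to $\Omega$, is $-K_{\pi^{-1}}a=O_1(e^{-2L+o(L)})$ by Lemmas 3 and 4. For $l=1,2$,

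$$
A^l=\frac1{2\pi i}\oint_{|\zeta+n|=\delta}(\zeta-E_0)^{-l}(H-\zeta)^{-1}\,d\zeta .
$$

Lemma 2 therefore shows that the terms of (16) containing $A$ are $O_1(e^{-4L+o(L)})$.

Next, $\langle u,U_\sigma u\rangle=\langle a,\partial_EK_\sigma a\rangle$. Thus

$$\mathcal N:=T^*\Pi T=I+O_1(e^{-2L+o(L)}).$$

For $k=1$ we use

$$
\langle u,(H-E_0)U_\sigma u\rangle=-\sum_{\pi\ne\rm id}\langle K_{\pi^{-1}}a,K_{\pi^{-1}\sigma}a\rangle .
$$

The terms with $\pi\ne\sigma$ are $O_1(e^{-4L+o(L)})$. The term $\pi=\sigma$ is $-\langle a,K_\sigma a\rangle$. It equals $-J_{ij}/\gamma$ when $\sigma=(ij)$. For every other $\sigma\ne\rm id$ it is $O_1(e^{-3L+o(L)})$, because $d_\sigma\ge3L$. Hence the isometry $\Pi T\mathcal N^{-1/2}$ gives (15). It preserves total spin, since every $P_\sigma$ does.

Finally, let $\iota$ be an isometry as in the statement, and put $\Lambda f(x)=f(\iota x_1,\dots,\iota x_n)$. The operator $\Lambda$ commutes with $H$, with $B$ and with permutations, and $\Lambda1_W=1_{W_\sigma}$. Uniqueness of the nonnegative eigenvector $a$ gives $\Lambda u=U_\sigma u$. This implies the assertion about $J_{ij}$. It also gives $\Lambda T=\operatorname{sgn}(\sigma)TP_\sigma^{-1}$, so $\mathcal N$ and $\mathcal M$ commute with $P_\sigma$. ∎

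## 4 Conical intersections of the ground state

Let $\omega=e^{2\pi i/3}$. We use the following standard facts about spins.

- The operator $\sum_{i<j}P_{(ij)}$ equals $S(S+1)$ plus a constant, where $S$ is the total spin.
- For $n=3$ and $n=4$, the subspace $D\subset\mathcal S$ of lowest spin has dimension two. It can be identified with $\mathbb C$ so that the transpositions act as the reflections $\xi\mapsto\omega^k\bar\xi$, $k=1,2,3$.
- For $n=3$, the index $k$ labels the sides of the triangle, and $D^\perp$ is the line of spin $3/2$. For $n=4$, it labels the pairs of opposite edges of the tetrahedron.

### 4.1 Three atoms

**Theorem 1.** *There is $L_0$ such that the following holds for $\mathrm H_3$ whenever all three sides are at least $L_0$.*

1. *The ground state has spin $1/2$, and $E_1=E_2$ if and only if the triangle is equilateral.*
2. *Every such equilateral triangle is a conical intersection. For fixed $L$ and sides $L+q_1,L+q_2,L+q_3$, as $q\to0$,*
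$$
E_2-E_1=C(L)\,|q_1+\omega q_2+\omega^2q_3|+O(|q|^2),\qquad C(L)>0 .
$$
*As $L\to\infty$, we have $C(L)=(4+o(1))J(L)=e^{-2L+o(L)}$, where $J(L)$ is the common exchange energy of the equilateral triangle.*

*Proof.* Let $r_k$ be the sides and $J_k$ their exchange energies. By Proposition 2, the eigenvalue of $\mathcal M$ with spin $3/2$ is $J_1+J_2+J_3+O(e^{-5L/2})$. The two eigenvalues on $D$ are $O(e^{-5L/2})\pm|z|$, where

$$
z=\sum_k\omega^kJ_k+\tilde z,\qquad \tilde z=O_1(e^{-5L/2}).
$$

Since $\max_kJ_k=e^{-2L+o(L)}$, the ground state has spin $1/2$. It is degenerate exactly when $z=0$.

At an equilateral triangle, $\mathcal M|_D$ commutes with rotation by $2\pi/3$. Hence $z=0$ and $E_2<E_3$. The $J_k$ are equal there, so $\tilde z=0$ too. Proposition 1 gives

$$
dz=-2J(L)\sum_k\omega^k\,dr_k+o(J(L)).
$$

This has rank two for large $L$, so the intersection is conical.

The gap $2|z|$ is a symmetric function of the sides. Thus $|dz(q)|^2$ is a permutation invariant quadratic form in $q$ that vanishes at $(1,1,1)$. It must be a multiple of $|\sum\omega^kq_k|^2$, and the last display identifies the multiple. This proves part 2.

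It remains to exclude other degeneracies. Label the sides so that $L=r_1\le r_2\le r_3=L+s$, with $s>0$.

Suppose first that $s\le L/10$. Interpolating the sides linearly joins the triangle to an equilateral one of side $L$. The path can be chosen with length $O(s)$, and its shortest side is always $L$. Integrating Proposition 1 along it gives $\log(J_3/J_1)=-(2+o(1))s$. Integrating the gradient of $\tilde z$ as well, we obtain

$$
J_1-J_3\ge cJ_1\min(s,1),\qquad|\tilde z|\le Ce^{-5L/2}\min(s,1). \tag{17}
$$

If $s>L/10$, then (17) follows directly from Lemmas 3 and 5.

Finally, $|\sum\omega^kJ_k|^2=\frac12\sum_{k<l}(J_k-J_l)^2$ and $J_1=e^{-2L+o(L)}$. So (17) implies $z\ne0$ for large $L$. ∎

In particular, the Jahn–Teller instability holds at these geometries. The lower surface, with or without nuclear repulsion, decreases linearly along every nonzero $q$ with $q_1+q_2+q_3=0$, because its smooth part has zero derivative in those directions by symmetry.

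### 4.2 Any number of atoms, without symmetry

**Theorem 2.** *For every $n\ge3$, the ground state of $\mathrm H_n$ has conical intersections with arbitrarily large minimal internuclear distance. Both states have spin $0$ if $n$ is even, and spin $1/2$ if $n$ is odd. For $n\ge4$ the geometries can be chosen asymmetric.*

*Proof.* By Theorem 1 we may assume $n\ge4$.

*Step 1: a reference geometry.* Let $Y$ contain an equilateral triangle of side $1$ if $n$ is odd, and a regular tetrahedron of side $1$ if $n$ is even. Arrange the other points in pairs of length $1$, with all groups at mutual distance at least $3$.

For $n\ge5$, place the midpoints of the pairs at distinct distances from the center of the simplex. Choose one midpoint that is fixed by no nontrivial symmetry of the simplex. Then $Y$ is asymmetric, and so is every nearby geometry.

Let $\Gamma$ be the set of pairs $ij$ with $|Y_i-Y_j|=1$. The differentials of their lengths,

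$$\ell_{ij}(y)=(Y_i-Y_j)\cdot(y_i-y_j),\qquad ij\in\Gamma,$$

are linearly independent. Hence there is a smooth family $Y(q)$, for small $q\in\mathbb R^\Gamma$, with $Y(0)=Y$ and with these lengths equal to $1+q_{ij}$.

*Step 2: equal exchange energies.* We claim that, as $t\to\infty$, there are geometries $R^t$ with $R^t/t\to Y$ at which all $J_{ij}$, $ij\in\Gamma$, have a common value $J^t=e^{-2t+o(t)}$.

For $n=4$, take $R^t=tY$ and use symmetry. For $n\ge5$, consider the map

$$
f_{ij}(q)=-\tfrac12\log J_{ij}\big(tY(q/t)\big)-t,\qquad |q|\le ct,
$$

with $c$ small and fixed. Proposition 1 gives $f(0)=o(t)$ and $Df=I+o(1)$. Thus $q\mapsto q-f(q)$ is a contraction of this ball into itself. Its fixed point is $o(t)$ and gives the claim with $J^t=e^{-2t}$.

*Step 3: the limiting matrix.* Use Proposition 1 for pairs in $\Gamma$, and Lemma 3 for the other pairs. By (15),

$$
\frac{\mathcal M(R^t+y)}{J^t}\longrightarrow\mathcal M_\infty(y)=\sum_{ij\in\Gamma}e^{-2\ell_{ij}(y)}P_{(ij)}\qquad\text{in }C^1(\{|y|\le1\}). \tag{18}
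$$

The ground space of $\mathcal M_\infty(0)$ is the space $D$ of the simplex, tensored with one singlet for each pair. It has dimension two and has the stated spin. It is invariant under every $\mathcal M_\infty(y)$. For small $y$ it carries the two lowest eigenvalues, separated from the others. The traceless part on it is $\xi\mapsto z_\infty(y)\bar\xi$, where

$$
z_\infty(y)=\sum_{k=1}^3\omega^k\sum_{ij\in\Gamma_k}e^{-2\ell_{ij}(y)} .
$$

Here $\Gamma_k$ is the $k$th side of the triangle or the $k$th pair of opposite edges. The differential of $z_\infty$ has rank two.

For $n\ge5$, put $y^*=0$. For $n=4$, choose a small $y^*$ for which the two numbers $e^{-2\ell_{ij}(y^*)}$, $ij\in\Gamma_k$, are $1\pm k\varepsilon$, with $\varepsilon>0$ small. In both cases $z_\infty(y^*)=0$.

*Step 4: persistence.* By (18), the Riesz projections onto the two lowest eigenvalues converge in $C^1$ near $y^*$. Project a fixed basis of the limiting space and orthonormalize it. This preserves total spin and gives smooth functions $z_t$ converging to $z_\infty$ in $C^1$.

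Restrict them to a plane through $y^*$ on which $dz_\infty$ is invertible. The inverse function theorem gives zeros $y^t\to y^*$ at which $dz_t$ has rank two. Thus $R^t+y^t$ is a conical intersection.

For $n\ge5$ it is asymmetric, because $(R^t+y^t)/t\to Y$. For $n=4$ it is nonplanar, and its six edge lengths $t+\ell_{ij}(y^*)+o(1)$ are distinct. It is therefore asymmetric as well. ∎

## 5 Crossings in general molecules

We return to arbitrary charges and put $Z=\sum_kZ_k$. We use three classical facts [17, 24, 25].

- The essential spectrum for $N$ electrons starts at the ground state energy $\mathcal E_{N-1}$ for $N-1$ electrons, where $\mathcal E_0=0$.
- If $N<Z+1$, the ground state energy is a discrete eigenvalue.
- Eigenfunctions below the essential spectrum decay exponentially.

Write $E^S_j$ for the $j$th eigenvalue in the subspace of $\mathcal H$ with total spin $S$.

**Theorem 3.** *Let $M\ge6$ and $1\le N<Z+1$. There is a spin $S$ such that, for infinitely many $j$, the equality $E_j^S(R)=E_{j+1}^S(R)$ holds at some asymmetric geometry $R$.*

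*Proof.* Let $R^0$ be a geometry on the third coordinate axis with all mutual distances distinct. Rotations about this axis commute with $H(R^0)$.

*Step 1: eigenspaces with nonzero angular momentum.* Work temporarily with complex functions and all spin components. Choose a ground state for $N-1$ electrons with axial orbital angular momentum $m_0$, and cut it off radially to the region $|x_i|<s$. For $N=1$ this factor is absent and $m_0=0$.

Given $m\in\mathbb Z$, add an electron in the orbital $s^{-3/2}f(x/s)$. Here $f$ is smooth, normalized, supported in $2<|x|<3$, and has angular momentum $m-m_0$. The supports are disjoint, so antisymmetrization produces no cross terms. By exponential decay, the energy is

$$
\mathcal E_{N-1}-\frac{2(Z-N+1)}s\int\frac{|f|^2}{|x|}+O(s^{-2}).
$$

For large $s$ this is below $\mathcal E_{N-1}$. Thus every angular momentum $m$ occurs in the discrete spectrum.

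Discrete eigenvalues have finite multiplicity, and there are finitely many possible spins. Hence, for some $S$, infinitely many real eigenspaces of spin $S$ in $\mathcal H$ carry a nontrivial action of the circle. Fix one of them and call it $\mathcal F$.

*Step 2: asymmetric geometries near $R^0$.* Identify the plane perpendicular to the axis with $\mathbb C$, and let

$$
\mathcal V=\Big\{\zeta\in\mathbb C^4:\ |\zeta|=1,\ \sum_k\zeta_k^2=0\Big\}.
$$

Define $R(\zeta)$ by displacing nucleus $k+2$ by $\varepsilon\zeta_k$, for $k=1,\dots,4$.

A plane containing all nuclei would contain the axis, since nuclei $1$ and $2$ have not moved. This would force $\zeta\in e^{i\alpha}\mathbb R^4$, which is impossible on $\mathcal V$. For small $\varepsilon$ the mutual distances remain distinct. So every $R(\zeta)$ is asymmetric.

*Step 3: the obstruction.* The operator $H(R)$ is norm resolvent continuous in $R$. For small $\varepsilon$, the space $\mathcal F$ therefore continues to spectral subspaces $\mathcal F(\zeta)$ of spin $S$. The orthogonal projections $\mathcal F(\zeta)\to\mathcal F$ are isomorphisms and commute with rotations.

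These subspaces thus define a real vector bundle, isomorphic to $\mathcal V\times_{S^1}\mathcal F$, over $\mathcal C=\mathcal V/S^1$. The base $\mathcal C$ is the smooth quadric in $\mathbb{CP}^3$. It is diffeomorphic to $S^2\times S^2$, and its hyperplane class $h$ satisfies $\int_{\mathcal C}h^2=2$.

Let $\pm m_1,\dots,\pm m_l$, with $l\ge1$, be the nonzero weights of the circle on $\mathcal F\otimes\mathbb C$. The complexified bundle has total Chern class $\prod_k(1-m_k^2h^2)$. Hence

$$
c_2=-\Big(\sum_km_k^2\Big)h^2\ne0 .
$$

Suppose all eigenvalues on $\mathcal F(\zeta)$ were simple for every $\zeta$. The bundle would then be a sum of real line bundles. These are trivial, since $\mathcal C$ is simply connected, and so $c_2=0$. This is a contradiction.

Two adjacent eigenvalues in this cluster therefore coincide at some $R(\zeta)$. Different choices of $\mathcal F$ give disjoint sets of indices $j$. ∎

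## 6 Conclusions and discussion

The exact Coulomb Hamiltonian has the cone and the sign change predicted by Herzberg and Longuet-Higgins for $\mathrm H_3$. From four atoms on, it also has the conical intersections without symmetry anticipated by Teller, in the ground state of a neutral molecule. The slope is obtained from positivity and a conserved current, with no knowledge of the prefactor of the exchange energy.

Two questions remain. Theorems 1 and 2 concern large internuclear distances, and the threshold is not explicit, so they do not follow the seam down to chemical bond lengths. Theorem 3 allows arbitrary nuclear charges, but it does not single out the ground state or show that the crossings are conical.
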